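# Asymptotic Stability of Large Stratified Equilibria of the 3D Vlasov–Maxwell System with Boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that plane-parallel atmospheres of arbitrary density are nonlinearly asymptotically stable for the three-dimensional two-species relativistic Vlasov–Maxwell system above a conducting wall. The inflow may be any neutral pair of smooth, decreasing, exponentially decaying functions of the energy. The gravity $g>0$ and an ambient vertical magnetic field are arbitrary, and the perturbations have no symmetry. The distributions, and the fields at bounded height, converge at the rate $t^{-5/4}$ in $\mathbb R^3_+$, where the steady state has infinite mass, and at the rate $t^{-3/2}$ in $\mathbb T^2\times\mathbb R_+$. The remaining field scatters to a vacuum wave. The proof uses no small parameter in the steady state: it combines the loss of free energy through the wall with the injectivity of a ray transform along the particle orbits. We also show that, for every $g$, there are arbitrarily dilute beam equilibria with growing modes.

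## 1. Introduction

A basic question in kinetic theory is whether a collisionless plasma *far from vacuum* returns to equilibrium after a small disturbance. For the Vlasov–Maxwell system, decay near vacuum is well understood [6, 1], and large-data global regularity for one species in the whole space was recently announced in [17]. Around nontrivial equilibria, one has Lyapunov and spectral stability under symmetry [8, 15], linear Landau damping [9], and asymptotic stability when collisions are added [5].

We consider the model of a stellar atmosphere studied in [3, 10]. Let $\Omega=\mathbb R^2\times\mathbb R_+$ or $\Omega=\mathbb T^2\times\mathbb R_+$, where $\mathbb T^2$ is any flat torus, and write $x=(x_\parallel,z)$. With $v^0_\pm=(m_\pm^2+|v|^2)^{1/2}$ and $\hat v_\pm=v/v^0_\pm$, the equations in normalized units are

$$
\begin{gathered}
\partial_tF_\pm+\hat v_\pm\cdot\nabla_xF_\pm+\big(\pm\mathbf E\pm\hat v_\pm\times(\mathbf B+B_0e_3)-m_\pm ge_3\big)\cdot\nabla_vF_\pm=0,\\
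(\nabla\cdot\mathbf E,\ \nabla\times\mathbf B-\partial_t\mathbf E)=\sum_\pm\pm\int_{\mathbb R^3}(1,\hat v_\pm)F_\pm\,dv,\\
\partial_t\mathbf B+\nabla\times\mathbf E=0,\qquad\nabla\cdot\mathbf B=0 .
\end{gathered}\tag{1.1}
$$

Here $B_0\in\mathbb R$ is an ambient field. The wall emits particles and is a perfect conductor:

$$
F_\pm=G_\pm\ \text{ on }\gamma_-=\{z=0,\ v_3>0\},\qquad \mathbf E_\parallel=0,\ \ \mathbf B_3=0\ \text{ on }\{z=0\}.\tag{1.2}
$$

Guo [7] showed that singularities can form at the grazing set $\gamma_0=\{z=v_3=0\}$, and Cao–Kim [3] constructed local Lipschitz solutions. For electrostatic models, asymptotic stability was proved by Kim [13] and Jin–Kim [12] under strong gravity, and by Suzuki–Takayama–Zhang [18] for weak sheaths.

The closest work is that of Jang–Kim [10]. They proved asymptotic stability for (1.1)–(1.2) in $\mathbb R^3_+$, with rate $t^{-1}$, under two restrictions. First, gravity is strong and the wall is cold, so the response of the plasma is a small perturbation of the vacuum wave equation. Second, the inflow is exponentially localized in $x_\parallel$, so waves leave the plasma in every direction. They observe at the end of [10, Section 5] that their argument breaks down in $\mathbb T^2\times\mathbb R_+$, and in that domain they treat only the vacuum. This leaves out the most classical steady state of the model, the barometric atmosphere above a wall at uniform temperature.

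**Overview of Main Results and Key Insights.** We remove both restrictions for isotropic inflows. To our knowledge, this is the first nonlinear asymptotic stability theorem for the collisionless three-dimensional Vlasov–Maxwell system with no smallness condition on the steady state.

**Informal Statement of Asymptotic Stability.** *Let $g>0$ and $B_0$ be arbitrary. Every neutral inflow that is a smooth, exponentially decaying, decreasing function of the energy generates a stratified steady state. This state attracts all small, smooth, compatible perturbations at an integrable rate, in both domains.*

**Informal Statement of Instability.** *In $\mathbb T^2\times\mathbb R_+$, for every $g>0$, there are smooth compactly supported inflows of arbitrarily small amplitude whose steady states are linearly unstable.*

It is suggested heuristically in [10] that a threshold in $g$ separates stability from instability. For plane-parallel states, both behaviors occur at every $g$, and the shape of the inflow decides between them. Our theorem does not contain that of [10], which allows anisotropic localized inflows and rougher data.

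## 2. Main Theorems, Difficulties and Strategy

### 2.1. Heuristic Explanation of the Difficulties and Ideas

There are three obstacles.

- **No small parameter.** A dense plasma reflects light and supports its own oscillations. We start from the classical free energy of a monotone equilibrium (see [8, 15]), which here can leave through the wall. An undamped mode must therefore do zero work along every orbit. This is a ray transform of Abel type, and we show that it is injective.
- **Waves that remain in the layer.** In vacuum, a wave with fixed horizontal frequency $k\ne0$ may decay only like $t^{-1/2}$, because of a resonance at the threshold $|\omega|=|k|$. The plasma removes this resonance, uniformly as $|k|\to\infty$. In $\mathbb R^3_+$ there is also a weakly damped surface wave as $k\to0$, which gives our exponent $5/4$.
- **Loss of derivatives.** The linear decay costs derivatives, but solutions are not smooth at $\gamma_0$. We blow up the grazing set and propagate conormal regularity. At top order we use the fact that the energy at emission is transported exactly by the *perturbed* flow.

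We borrow several tools. The control of travel times by the energy comes from [13, 12, 10], and the kinetic weight from [7]. Conormal spaces are used as in [16], and the passage from threshold behavior to decay follows [11]. Pairing bounded high norms with decaying low norms is the scheme of [14]. Limiting absorption for dispersive layered media with a local response law is studied in [4].

### 2.2. Main Theorem 1: Steady States of Arbitrary Size

We take $G_\pm=\mu_\pm(v^0_\pm)$, where $\mu_\pm\in C^\infty([m_\pm,\infty))$ are nonnegative and not identically zero. For some $\beta>0$ and all $j\ge0$ we assume

$$
\mu_\pm'<0\ \text{ wherever }\mu_\pm>0,\qquad|\mu_\pm^{(j)}(s)|\le C_je^{-\beta s},\qquad\int\mu_+(v^0_+)\,dv=\int\mu_-(v^0_-)\,dv.\tag{2.1}
$$

This includes Jüttner distributions with any common density and any two temperatures.

**Theorem 2.1 (Stratified Steady States).** *Let $g>0$, $B_0\in\mathbb R$, and assume (2.1). There is a unique smooth $\phi(z)$ with $\phi(0)=0$, $\phi'(\infty)=0$ and $\Phi_\pm:=m_\pm gz\pm\phi\ge0$ such that*

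$$
F_{\pm,\rm st}=\mu_\pm(H_\pm),\qquad H_\pm=v^0_\pm+\Phi_\pm(z),\qquad\mathbf E_{\rm st}=-\phi'e_3,\qquad\mathbf B_{\rm st}=0\tag{2.2}
$$

*solves (1.1)–(1.2). Moreover, for some $c>0$,*

$$
\Phi_\pm'\ge c,\qquad|\phi^{(j)}(z)|\le C_je^{-cz}\quad(j\ge1).\tag{2.3}
$$

### 2.3. Main Theorem 2: Dynamical Asymptotic Stability

Set $f_\pm=F_\pm-F_{\pm,\rm st}$ and $u=(\mathcal E,\mathcal B)=(\mathbf E-\mathbf E_{\rm st},\mathbf B)$. Let $\varpi=\langle x_\parallel\rangle^{-4}$ on $\mathbb R^2$ and $\varpi=1$ on $\mathbb T^2$. We assume that the data are $C^{45}$ and that

$$
|\nabla_{x,v}^jf_\pm^{\rm in}|\le\varepsilon\varpi e^{-\beta H_\pm},\qquad|\nabla_x^ju^{\rm in}|\le\varepsilon\varpi e^{-\beta z},\qquad 0\le j\le45.\tag{2.4}
$$

The equations determine formal time derivatives $(f_{\pm,j},\mathcal E_j,\mathcal B_j)$ at $t=0$. We call the data *compatible* if they satisfy the two Gauss laws and if these derivatives satisfy the homogeneous form of (1.2) for $0\le j\le21$. The second condition holds, for example, when the perturbation vanishes near the wall.

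**Theorem 2.2 (Asymptotic Stability).** *Fix any steady state from Theorem 2.1. Let $\sigma=5/4$ if $\Omega=\mathbb R^3_+$ and $\sigma=3/2$ if $\Omega=\mathbb T^2\times\mathbb R_+$. There are $\varepsilon_0,C>0$ such that compatible data satisfying (2.4) with $\varepsilon\le\varepsilon_0$ generate a global solution with the following properties.*

1. *The field $u$ is $C^1$, and $F_\pm$ is continuous and is $C^1$ away from $\gamma_0$. Also $\sup_{t\ge0}\|u(t)\|_{L^2\cap W^{1,\infty}}\le C\varepsilon$.*
2. *For all $t\ge0$, $x\in\Omega$ and $v\in\mathbb R^3$,*
$$
e^{\beta H_\pm/4}\big(|f_\pm|+|\nabla_vf_\pm|\big)+\langle z\rangle^{-3}|u|\le C\varepsilon\langle t\rangle^{-\sigma}.\tag{2.5}
$$
3. *There is a finite-energy solution $u_\infty$ of the source-free Maxwell equations with the conductor condition such that $\|u(t)-u_\infty(t)\|_{L^2}\to0$. In $\mathbb R^3_+$ we also have $\|u(t)\|_{L^\infty}\to0$.*

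*The solution is unique among those with $u\in L^\infty_{\rm loc}([0,\infty);L^2\cap W^{1,\infty})$ and with $F_\pm$ transported along characteristics. Nonnegativity of $F_\pm$ is preserved.*

The proof uses neutrality only through (2.3). We do not claim that the rates or the number of derivatives are optimal.

### 2.4. Main Theorem 3: Instability of Dilute Beams

**Theorem 2.3 (Linear Instability).** *Let $\Omega=\mathbb T^2\times\mathbb R_+$, $B_0=0$ and $g>0$. There are $0\le G_\pm\in C_c^\infty(\{v_3>0\})$ with the following property. For every sufficiently small $\eta>0$, the inflow $\eta G_\pm$ generates a steady state with $\mathbf E=\mathbf B=0$, and the linearized system has a finite-energy mode with growth rate comparable to $\eta^2$.*

**Notation.** We usually drop the species index, and write $\nu=-\mu'\ge0$. Constants depend on the steady state, $B_0$, $\beta$ and $\Omega$, but never on the final time $T$. The tangential and conormal derivatives are

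$$
\partial=(\partial_t,\nabla_{x_\parallel}),\qquad\Gamma=\Big(\partial,\ \frac z{1+z}\partial_z\Big).
$$

We write $U_j=|\Gamma^{\le j}u|$ for the sum of the moduli of all $\Gamma$-derivatives of order at most $j$. Fix $a>0$ small compared with $\beta$ and $\beta\inf\Phi'_\pm$. For functions on $(-\infty,T]\times\Omega$, put

$$
\|\psi\|_{p,\theta}=\sup_{t\le T}\langle t\rangle^\theta\|\langle z\rangle^{-3}\psi(t)\|_{L^p},\qquad\|\psi\|^*_{p,\theta}=\sup_{t\le T}\langle t\rangle^\theta\|e^{2az}\psi(t)\|_{L^p}.
$$

A four-current $\mathbf j=(\rho,J)$ is *conserved* if $\partial_t\rho+\nabla\cdot J=0$.

## 3. Characteristics for Wave and Transport Dynamics

### 3.1. Potential Representation at a Fixed Frequency

Consider functions proportional to $e^{i(k\cdot x_\parallel-\omega t)}$ with $\operatorname{Im}\omega\ge0$. Let $\zeta^2=\omega^2-|k|^2$, with $\operatorname{Im}\zeta>0$ for $\operatorname{Im}\omega>0$, and extend $\zeta$ continuously to real $\omega$. For real $\omega$, either $\zeta\in i[0,\infty)$, or $\zeta$ is real with the sign of $\omega$. The Dirichlet Green function of $-\partial_z^2-\zeta^2$ is

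$$
\mathfrak G_\zeta(z,y)=\frac i{2\zeta}\big(e^{i\zeta|z-y|}-e^{i\zeta(z+y)}\big)=\frac12\int_{|z-y|}^{z+y}e^{i\zeta s}ds.\tag{3.1}
$$

It is regular at $\zeta=0$, whereas the Neumann Green function is not. We therefore treat $b=A_3(0)$ as an additional unknown. For $\mathbf j\in Y:=L^1(\mathbb R_+,e^{az}dz;\mathbb C^4)$ and $b\in\mathbb C$, define

$$
(\varphi,A)=\mathfrak G_\zeta\mathbf j+be^{i\zeta z}(0,e_3),\qquad E=i\omega A-(ik,\partial_z)\varphi,\qquad B=(ik,\partial_z)\times A.\tag{3.2}
$$

Then

$$
A_3'(0)=i\zeta b+\int_0^\infty e^{i\zeta y}J_3(y)\,dy.\tag{3.3}
$$

For real $\zeta$ we have $(\varphi,A)=(\varphi_\infty,A_\infty)e^{i\zeta z}+o(1)$ at infinity, and this expansion can be differentiated once. For $\operatorname{Im}\zeta>0$ the potentials decay, and we set $(\varphi_\infty,A_\infty)=0$.

**Lemma 3.1.** *Let $\mathbf j\in Y$ be conserved. For real $\omega$,*

$$
\operatorname{Re}\int_0^\infty\bar E\cdot J\,dz+\omega\operatorname{Re}\zeta\,\big(|A_\infty|^2-|\varphi_\infty|^2\big)=\omega\operatorname{Im}\big(\bar bA_3'(0)\big).\tag{3.4}
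$$

*If $A_3'(0)=0$, then $(E,B)$ solves Maxwell's equations with source $\mathbf j$ and the conductor condition. In that case, for real $\omega$, the second term in (3.4) is nonnegative.*

*Proof.* Conservation and $\varphi(0)=0$ give $\int\bar E\cdot J=-i\omega\int(\bar A\cdot J-\bar\varphi\rho)$. Green's formula for each component gives (3.4).

The function $-i\omega\varphi+ik\cdot A_\parallel+A_3'$ is annihilated by $\partial_z^2+\zeta^2$. If $A_3'(0)=0$, it vanishes at the wall, and its behavior at infinity forces it to vanish identically. This is the Lorenz gauge, so Maxwell's equations hold. For real $\zeta\ne0$ it gives $\omega\varphi_\infty=(k,\zeta)\cdot A_\infty$, whence $|\varphi_\infty|\le|A_\infty|$. ∎

### 3.2. Relativistic Trajectories

Define

$$
\|u\|_X=\sup_{t\le T}\big(\|\Gamma^{\le20}u(t)\|_{L^2}+\|\Gamma^{\le19}\partial_zu(t)\|_{L^2}\big).
$$

Sobolev's inequality in $x_\parallel$ and in $z$ gives $U_{17}\lesssim\|u\|_X$. A field on $(-\infty,T]\times\Omega$ is *admissible* if it vanishes for $t\le-1$ and $\|u\|_X\le\varepsilon_1$, where $\varepsilon_1$ is a small constant. It need not solve any equation. For such a field, set

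$$
\mathcal F=\pm(\mathcal E+\hat v\times\mathcal B),\qquad K=-\Phi'e_3\pm B_0\hat v\times e_3+\mathcal F,\qquad L=\partial_t+\hat v\cdot\nabla_x+K\cdot\nabla_v.
$$

Then $-K_3\approx1$ and $LH=\pm\hat v\cdot\mathcal E$. The flow $(X,V)$ of $L$ preserves $dx\,dv$. We write $t_{\bf b}$ for the backward exit time, $L^{-1}$ for integration along the flow starting from $\gamma_-$, and $L_0$ for the operator with $u=0$.

To speak of complete trajectories, we extend $u$ beyond $T$ by reflection. The functions estimated below depend only on the past. We denote the maximal height of a trajectory by $h$ and its total flight time by $t_*$.

**Lemma 3.2 (Weight Comparison).** *On each trajectory, $H$ varies by at most a factor $2$, and*

$$
\Delta:=v_3\hat v_3-2zK_3\approx h\lesssim H,\qquad|V_3|\lesssim t_*\lesssim\sqrt{hH},\qquad\int\frac{ds}{V^0}\lesssim\log(2+H).
$$

*Proof.* Measure $s$ from the apex, where $V^0=V^0_*$. Then $|V_3|\approx|s|$, and $|V_\parallel|$ changes at rate $O(\varepsilon_1)$. Hence $V^0\approx V^0_*+|s|$, and

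$$
h-X_3(s)\approx\frac{s^2}{V^0_*+|s|}\approx V_3\hat V_3 .
$$

This gives $\Delta\approx h$ and $t_*\approx h+(hV_*^0)^{1/2}$. At the apex, $H\approx V^0_*+h$. Since $|LH|\lesssim\varepsilon_1$, the remaining claims follow. ∎

### 3.3. Vector Fields at the Grazing Set

Put $\alpha=(z+v_3^2)^{1/2}$ and $w=v_3/\alpha\in[-1,1]$. We use $w$ and $(t,x_\parallel,v_\parallel,\log\alpha)$ as coordinates. The coordinate derivatives other than $\partial_w$ are

$$
Z=(\partial,\nabla_{v_\parallel},S),\qquad S=2z\partial_z+v_3\partial_{v_3}.
$$

A direct computation gives

$$
L=-\frac\delta\alpha(\partial_w+\mathbf c\cdot Z),\qquad\partial_{v_3}=\frac1\alpha\big(wS+(1-w^2)\partial_w\big),\tag{3.5}
$$

where

$$
\delta=\frac{w^2}{2v^0}-(1-w^2)K_3,\qquad\mathbf c=-\frac1\delta\Big(\alpha,\ \alpha\hat v_\parallel,\ \alpha K_\parallel,\ w\Big(\frac1{2v^0}+K_3\Big)\Big).
$$

We have $1/v^0\lesssim\delta\lesssim1$. Thus $w$ decreases from $1$ to $-1$ along each trajectory, and $Z$ is tangent to $\gamma_-=\{w=1\}$. Lemma 3.2 gives $\sqrt h\lesssim\alpha\lesssim\sqrt{hH}$.

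Let $\operatorname{av}\psi=\int_w^1|\psi|\,dw'$, where the integral is taken along the backward trajectory. We write $P\lessapprox Q$ if

$$
P\le Ce^{C(\varepsilon_1H+\sqrt H)}Q
$$

with $C$ independent of $\varepsilon_1$. For small $\varepsilon_1$, such factors are absorbed by the decay of $\mu$.

**Lemma 3.3.** *Let $u$ be admissible, let $q=L^{-1}\psi$, and let $j\le20$. Suppose $Z^{\le j}u$ and $Z^{\le j}\psi$ are continuous up to the wall. Put*

$$
\psi_j=|Z^{\le j}\psi|+\mathbf 1_{j>10}\,\psi^*U_j,
$$

*where $\psi^*$ is the supremum of $|Z^{\le10}\psi|$ on the backward trajectory. Then*

$$
|Z^{\le j}q|\lessapprox\alpha\operatorname{av}\psi_j,\qquad\text{and}\qquad|\nabla_vZ^{\le j-1}q|\lessapprox\psi_j+\operatorname{av}\psi_j\quad\text{if }j\ge1.
$$

*Proof.* We first bound the Gronwall factor. Fix a trajectory. Expand any vector field in the frame $(Z,L)$. Let $|\cdot|_*$ be the sum of the moduli of its $Z$-coefficients, with the coefficient of $S$ multiplied by $1+h$.

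The field $L_\perp=\hat v_3\partial_z+K_3\partial_{v_3}$ satisfies $|L_\perp|_*\lesssim1$. Since $\partial_{v_3}=\Delta^{-1}(\hat v_3S-2zL_\perp)$, we get

$$
|\nabla_v|_*+|\hat v_3\partial_z|_*\lesssim\mathfrak b:=1+|\hat v_3|/h .
$$

The commutators are

$$
\begin{aligned}
[\partial,L]&=\partial\mathcal F\cdot\nabla_v,\\
[\partial_{v_i},L]&=\partial_{v_i}\hat v\cdot\nabla_x+\partial_{v_i}K\cdot\nabla_v\qquad(i=1,2),\\
[S,L]&=-L_\perp-\hat v_3^2\,\hat v\cdot\nabla_x+SK\cdot\nabla_v .
\end{aligned}
$$

Here $\partial_{v_i}\hat v_3=-\hat v_i\hat v_3/v^0$ and $|SK|\lesssim1+\varepsilon_1z$. Therefore

$$
|[\partial,L]|_*+|[\nabla_{v_\parallel},L]|_*+\frac{|[S,L]|_*}{1+h}\lesssim\Big(\varepsilon_1+\frac1{v^0}+\frac1{1+h}\Big)\mathfrak b .
$$

Since $\int|\hat V_3|\,ds=2h$, Lemma 3.2 bounds the time integral of the right side by $C(\varepsilon_1H+\sqrt H)$. Modulo $L$, we have $[Z,L]=-\frac\delta\alpha(Z\mathbf c)\cdot Z$. Thus, once $S$ is normalized by $1+h$, the matrix $Z\mathbf c$ obeys the same bound in $L^1(dw)$.

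Now differentiate $(\partial_w+\mathbf c\cdot Z)q=-\alpha\psi/\delta$. This is justified by the differentiable dependence of ordinary differential equations on their data, with $w$ as time. The derivatives $Z^jq$ vanish at $w=1$. Their equations contain top-order terms $Z\mathbf c\,Z^jq$, whose Gronwall factor is $\lessapprox1$. The other terms are

$$
Z^j(\alpha\psi/\delta),\qquad Z^i\mathbf c\,Z^{j-i+1}q\quad(2\le i\le j).
$$

Since $U_{10}\lesssim1$, we have $|Z^i\mathbf c|+|Z^i\delta^{-1}|\lessapprox1+U_i$. If $i>10$, then $j-i+1\le10$ and $|Z^{j-i+1}q|\lessapprox\alpha\psi^*$ by the lower-order case. The first estimate follows by induction on $j$.

The equation then gives $|\partial_wZ^{\le j-1}q|\lessapprox\alpha(\psi_j+\operatorname{av}\psi_j)$. The second estimate follows from (3.5). ∎

**Lemma 3.4.** *Let $1\le p\le\infty$, $\theta\ge0$ and $\eta>0$. For functions $\psi(t,x)$ and $q(t,x,v)$,*

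$$
\sup_t\langle t\rangle^\theta\|e^{-\eta H}\operatorname{av}\psi\|_{L^p_{x,v}}\lesssim\|\psi\|_{p,\theta},\qquad\sup_t\langle t\rangle^\theta\|e^{\eta H/4}L^{-1}q\|_{L^p_{x,v}}\lesssim\sup_t\langle t\rangle^\theta\|e^{\eta H}q\|_{L^p_{x,v}} .
$$

*Proof.* A backward time $\tau\le t_{\bf b}$ satisfies $\tau\lesssim H$. Part of the exponential weight therefore supplies a factor $e^{-c\tau}$. The second estimate now follows from Minkowski's inequality and preservation of measure.

The first estimate is immediate for $p=\infty$. For $p<\infty$, we have $|dw|\lesssim\sqrt H\,t_*^{-1}d\tau$. Jensen's inequality and $t_*\gtrsim(\tau|V_3|)^{1/2}$ give

$$
(\operatorname{av}\psi)^p\lesssim H^{p/2}\int_0^{t_{\bf b}}\tau^{-1/2}\,|V_3(t-\tau)|^{-1/2}\,|\psi(t-\tau,X(t-\tau))|^p\,d\tau .
$$

Change variables by the flow for each $\tau$. The conclusion follows because $|v_3|^{-1/2}$ and $\tau^{-1/2}$ are locally integrable. ∎

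## 4. Construction of the Steady States

*Proof of Theorem 2.1.* Let $n_\pm(s)=\int\mu_\pm(v^0_\pm+s)\,dv$ for $s\ge0$. Extend $n_\pm$ to smooth, bounded, nonincreasing functions on $\mathbb R$. The convex functional

$$
\int_0^\infty\Big(\frac12|\phi'|^2+\sum_\pm\int_{m_\pm gz\pm\phi}^\infty n_\pm(s)\,ds\Big)dz
$$

has a minimizer in $\{\phi(0)=0,\ \phi'\in L^2\}$ by the direct method. The minimizer solves $-\phi''=n_+(\Phi_+)-n_-(\Phi_-)$. Since $|\phi|\lesssim\sqrt z$, the right side decays exponentially. Hence so do all derivatives of $\phi$.

Let $\varkappa_\pm=-n_\pm'(\Phi_\pm)\ge0$ and $y=\Phi_+'$. Differentiating the equation gives

$$
y''=(\varkappa_++\varkappa_-)y-\varkappa_-(m_++m_-)g\le(\varkappa_++\varkappa_-)y.
$$

Neutrality gives $y'(0)=0$. Let $\psi\ge1$ solve $\psi''=(\varkappa_++\varkappa_-)\psi$ with $\psi(0)=1$ and $\psi'(0)=0$. The Wronskian $y'\psi-y\psi'$ is nonincreasing and vanishes at $0$, so $y/\psi$ is nonincreasing. Since $y(\infty)=m_+g>0$, we get $y>0$ everywhere. The same argument applies to $\Phi_-'$. This proves (2.3) and $\Phi_\pm\ge0$.

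The functions (2.2) solve the Vlasov equations and carry no current. Finally, the difference $d$ of two solutions satisfies $dd''\ge0$ and $d(0)=0$, and $d'$ decays exponentially. Integration by parts gives $d=0$. ∎

## 5. Decay for the Linearized System

The linear response of the plasma is the conserved four-current

$$
\mathcal R\mathcal E=\sum_\pm\int(1,\hat v)\,\nu(H)\,L_0^{-1}(\hat v\cdot\mathcal E)\,dv .
$$

It commutes with $\partial$, and Lemma 3.4 gives $\|\mathcal R\mathcal E\|^*_{p,\theta}\lesssim\|\mathcal E\|_{p,\theta}$.

In this section, $u$ is a finite-energy solution of Maxwell's equations with the conductor condition and four-current $\mathcal R\mathcal E+\mathbf s$. Both $u$ and $\mathbf s$ vanish for $t\le-1$. The source $\mathbf s$ is necessarily conserved. If $q=L_0^{-1}(\hat v\cdot\mathcal E)$, then $\nu q\,\hat v\cdot\mathcal E=\frac12L_0(\nu q^2)$, whose integral over the past is nonnegative. Thus

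$$
\|u(t)\|_{L^2}\le\int_{-1}^t\|\mathbf s(t')\|_{L^2}dt'.\tag{5.1}
$$

**Proposition 5.1.** *We have*

$$
\|\partial^{\le10}u\|_{\infty,\sigma}+\|\partial^{\le10}u\|_{2,3/4}\lesssim\|\partial^{\le19}\mathbf s\|^*_{2,\sigma}+\|\partial^{\le1}\mathbf s\|^*_{1,3/2}.
$$

*On the torus, or if the horizontal frequencies of $\mathbf s$ lie in $\{|k|\ge\eta\}$ for some $\eta>0$, we also have $\|u\|_{2,\sigma}\lesssim_\eta\|\partial^{\le19}\mathbf s\|^*_{2,\sigma}$.*

### 5.1. The Dispersion Operator

At frequency $(\omega,k)$, we have $\mathcal RE=\sum_\pm\int(1,\hat v)\nu\,\mathcal W\,dv$, where

$$
\mathcal W(z,v)=\int_0^{t_{\bf b}}e^{i\vartheta(\tau)}\hat V\cdot E(X_3)\,d\tau,\qquad\vartheta(\tau)=\int_0^\tau(\omega-k\cdot\hat V_\parallel)\,d\tau'.
$$

Here $(X_3,V)$ is the steady trajectory, followed backward. Since $t_{\bf b}+h\lesssim H$, preservation of measure shows that $\mathcal R:L^1(e^{-az}dz)\to Y$ is bounded. The same holds for its derivatives in $(\omega,k)$. For real $\omega$, the computation leading to (5.1) gives

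$$
\operatorname{Re}\int\bar E\cdot J\,dz=\mathcal Q[E]:=\frac12\sum_\pm\int_{v_3<0}|\hat v_3|\,\nu\,|\mathcal W(0,v)|^2dv,\qquad(\rho,J)=\mathcal RE.\tag{5.2}
$$

If $E$ is given by (3.2), we can integrate the derivative of $\varphi$ along the trajectory, as in [15]:

$$
\mathcal W=-\varphi+i\omega\int_0^{t_{\bf b}}e^{i\vartheta}(\hat V\cdot A-\varphi)\,d\tau.\tag{5.3}
$$

Using (3.2), define an operator on $Y\times\mathbb C$ by

$$
\mathcal T(\mathbf j,b)=\big(\mathbf j-\mathcal RE,\ A_3'(0)\big).
$$

On bounded sets of $(\mathbf j,b)$, the field $E$ is bounded in $L^\infty$ and in $W^{1,1}_{\rm loc}$. Hence $\mathcal T-I$ is compact.

Put $\lambda=|\omega|+|k|$, and regard $\omega,k,\zeta$ as independent variables when differentiating. By (3.1), $\mathcal T$ is $C^2$ in these variables for $\operatorname{Im}\omega,\operatorname{Im}\zeta\ge0$. Its derivatives of order at most two are $O(\langle\lambda\rangle)$ when $|\zeta|\le\lambda$. The corresponding derivatives of $(E,B)(z)$ are $O(\langle\lambda\rangle\langle z\rangle^2)\|(\mathbf j,b)\|$.

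We write $D(z)=\sum_\pm\int\nu\,dv$. Thus $D\ge0$ and $D(0)>0$.

### 5.2. Absence of Real Resonances

**Lemma 5.2.** *The operator $\mathcal T$ is invertible for all real $(\omega,k)\ne0$.*

*Proof.* It suffices to prove injectivity. Suppose $\mathcal T(\mathbf j,b)=0$.

If $\omega=0$, then (5.3) gives $\mathbf j=(-D\varphi,0)$. Thus $\varphi''=(|k|^2+D)\varphi$, with $\varphi$ bounded and $\varphi(0)=0$. So $\varphi=0$. Since $\zeta\ne0$, (3.3) gives $b=0$.

Let $\omega\ne0$. Lemma 3.1 and (5.2) give $\mathcal Q[E]=0$. Label an orbit by its maximal height $h$ and its horizontal momentum $p$ at the apex, and measure $s$ from the apex. By continuity,

$$
I(p,h):=\int_{\rm orbit}e^{-i\Theta(s)}\hat V\cdot E(X_3)\,ds=0,\qquad\Theta(s)=\int_0^s(\omega-k\cdot\hat V_\parallel)\,ds',\tag{5.4}
$$

on every orbit with $\mu>0$.

By (2.3), $\varrho=\operatorname{sgn}(s)\sqrt{h-X_3(s)}$ is a smooth parameter on the orbit, and $\hat V_3ds=-2\varrho\,d\varrho$. Only the even parts in $\varrho$ of the coefficients contribute to (5.4). These are smooth functions of $(\varrho^2,h)$. Therefore

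$$
I(p,h)=\int_0^h\big[N_p(z,h)\cdot E_\parallel(z)+(h-z)\tilde N_p(z,h)E_3(z)\big]\frac{dz}{\sqrt{h-z}},
$$

with $N_p$ and $\tilde N_p$ smooth. The vector $N_p(h,h)$ is a positive multiple of $p$. For $p=0$ we have $N_0=0$ and $\tilde N_0(h,h)=2i\partial_\varrho\Theta(0)\ne0$.

We recall the uniqueness theorem for Abel equations. Suppose $\int_0^h(h-z)^{-1/2}N(z,h)y(z)\,dz=0$ for all $h$ in an interval $[0,h_0]$, where $N$ is a smooth matrix that is invertible on the diagonal. Then $y=0$ on that interval. Indeed, multiplying by $(h_1-h)^{-1/2}$ and integrating over $h<h_1$ gives a Volterra equation whose kernel is smooth and invertible on the diagonal. Differentiation and Gronwall's inequality finish the argument.

Apply this first to $\partial_hI(0,h)=0$, which gives $E_3=0$. Then apply it to the pair $I(\eta e_1,h)=I(\eta e_2,h)=0$ with $\eta$ small, which gives $E_\parallel=0$. Thus $E$ vanishes at every height reached by either species. Hence $\mathbf j=\mathcal RE=0$. Then $E_3=i\omega be^{i\zeta z}$, so $b=0$. ∎

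### 5.3. High Frequencies

**Lemma 5.3.** *For each $\lambda_0>0$, the norm of $\mathcal T^{-1}$ is bounded on the set of real $(\omega,k)$ with $\lambda\ge\lambda_0$.*

*Proof.* Compact sets are covered by Lemma 5.2. Since $1-|\hat V|\gtrsim H^{-2}$, for large $|k|$ we have

$$
|\vartheta'|\gtrsim|k|H^{-2}\qquad\text{if }|\zeta|\le|k|^{3/4}\text{ and }H\le|k|^{1/5}.\tag{5.5}
$$

*Step 1: $|\zeta|$ large.* By (3.1), the potentials are superpositions of the functions $\zeta^{-1}e^{i\zeta|z-y|}$, $y\ge0$, with total mass $\lesssim\|\mathbf j\|_Y+|\zeta b|$. In view of (5.3), consider

$$
Q_y=\omega\int_0^{t_{\bf b}}e^{i\psi}(1,\hat V)\,d\tau,\qquad\psi=\vartheta+\zeta|X_3-y|.
$$

The interval splits into at most three pieces on which $\psi$ is smooth, $\operatorname{Im}\psi\ge0$ and $|\psi''|\lesssim\lambda$.

- If $\zeta$ is real, then $|\psi'|\ge|\omega|(1-|\hat V|)$. Integration by parts gives $|Q_y|\lesssim H^5$.
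- If $\zeta$ is imaginary and $|\zeta|\le|k|^{3/4}$, then (5.5) gives the same bound for $H\le|k|^{1/5}$. For larger $H$, we have $|Q_y|\lesssim|\omega|H\lesssim H^6$.
- If $\zeta$ is imaginary and $|\zeta|\ge|k|^{3/4}$, preservation of measure gives $\iint e^{az}\nu|Q_y|\,dz\,dv\lesssim|\omega|/|\zeta|\le|\zeta|^{1/3}$.

In all cases, $\|\mathcal RE\|_Y\lesssim|\zeta|^{-2/3}(\|\mathbf j\|_Y+|\zeta b|)$. Together with (3.3), this bounds $\mathcal T^{-1}$ for $|\zeta|\ge\zeta_0$, where $\zeta_0$ is a large constant.

*Step 2: $|\zeta|\le\zeta_0$ and $|k|\to\infty$.* Take any such sequence. After rotating about $e_3$ and passing to a subsequence, we may assume that $k=k_1e_1$, that $k_1/\omega\to1$, and that $\zeta$ converges. It suffices to show that $\mathcal T$ converges in norm to an invertible operator.

Let $\|(\mathbf j,b)\|\le1$. The potentials and their first derivatives are bounded, and the latter have total variation $O(H)$ along an orbit. On $\{H\le|k|^{1/5}\}$, integrate by parts twice in (5.3), using (5.5). This gives

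$$
\mathcal W=\frac{\hat v_1(\varphi-A_1)-\hat v_2A_2-\hat v_3A_3}{1-\hat v_1}+b\,e^{i\vartheta(t_{\bf b})}\frac{\hat V_3}{1-\hat V_1}\bigg|_{\tau=t_{\bf b}}+O\Big(\frac{H^C}{|k|}\Big).\tag{5.6}
$$

On $\{H>|k|^{1/5}\}$ the same formula holds trivially, after increasing $C$.

The moments of the middle term tend to zero in $Y$. To see this, fix $(z,|v_\parallel|,v_3)$ and integrate in the polar angle $\theta$ of $v_\parallel$. The phase is $\omega t_{\bf b}-k_1\ell\cos(\theta-\theta_0)$, where $\ell$ is the horizontal distance from the point of emission. The quantities $t_{\bf b},\ell,\theta_0$ do not depend on $\theta$. On an orbit with $v_\parallel\ne0$, the distance $\ell$ vanishes at only finitely many times. So $\ell\ne0$ almost everywhere, and stationary phase and dominated convergence apply.

The limiting response is therefore given by the moments of the first term of (5.6). It has the form

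$$
\rho=J_1=\tilde D(z)(\varphi-A_1),\qquad J_i=-\omega_p^2(z)A_i\quad(i=2,3),\qquad\omega_p^2=\sum_\pm\int\frac{\nu\,\hat v_2^2}{1-\hat v_1}\,dv.
$$

Here $\omega_p^2$ is nonnegative, decays exponentially, and is positive at $z=0$.

The limiting operator is again the identity plus a compact operator. On its kernel, $\varphi-A_1=\mathfrak G_\zeta(\rho-J_1)=0$, so $\rho=J_1=0$. The other components satisfy

$$
-A_i''+\omega_p^2A_i=\zeta^2A_i,\qquad A_2(0)=A_3'(0)=0.
$$

If $\zeta^2\le0$, multiplying by $\bar A_i$ and integrating gives $A_i=0$. If $\zeta^2>0$, then $A_i$ is a multiple of a real solution and is asymptotic to $Ce^{i\zeta z}$. This forces $C=0$, and then $A_i=0$ because $\omega_p^2\in L^1$. The kernel is thus trivial. ∎

### 5.4. Low Frequencies and the Surface Wave

For conserved $\mathbf s$, let $M\mathbf s$ be the field $(E,B)$ of $\mathcal T^{-1}(\mathbf s,0)$. We measure such operators from $Y$ to $\langle z\rangle^2L^\infty$. In this subsection, *regular* means having bounded derivatives up to order two in $(\omega,k,\zeta)$ near the origin.

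**Lemma 5.4.** *There are $\lambda_0,a_0>0$ such that, for $0<\lambda\le2\lambda_0$,*

$$
M=M_0+M_1/\Lambda .
$$

*Here $M_0$ is regular. The operator $M_1$ and the scalar $\Lambda-i\zeta$ are quadratic forms in $(\omega,k)$ with regular coefficients. For real $\omega$,*

$$
|\Lambda|\gtrsim\Lambda_*:=|\zeta-ia_0\omega^2|+\lambda^3.\tag{5.7}
$$

*Proof.* Write $\mathcal RE=\mathcal K\mathbf j+i\omega b\,\mathcal R(e^{i\zeta z}e_3)$. At the origin, $\mathcal K\mathbf j=(-D\,\mathfrak G_0\rho,0)$. The equation $\varphi''=D\varphi$ has no nonzero bounded solution with $\varphi(0)=0$. So $I-\mathcal K$ is invertible for small $\lambda$. The first equation of $\mathcal T(\mathbf j,b)=(\mathbf s,0)$ then gives

$$
\mathbf j=\mathbf j^{\mathbf s}+i\omega b\,\mathbf j^1,\qquad\mathbf j^{\mathbf s}=(I-\mathcal K)^{-1}\mathbf s,\qquad\mathbf j^1=(I-\mathcal K)^{-1}\mathcal R(e^{i\zeta z}e_3).
$$

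Both currents are conserved. For any conserved $\mathbf j$, integration by parts gives

$$
\int_0^\infty e^{i\zeta y}J_3\,dy=\mathfrak l(\mathbf j):=-i\int_0^\infty\Big(\int_0^ye^{i\zeta y'}dy'\Big)(\omega\rho-k\cdot J_\parallel)\,dy.
$$

The second equation therefore reads

$$
\Lambda b=-\mathfrak l(\mathbf j^{\mathbf s}),\qquad\Lambda=i\zeta+i\omega\,\mathfrak l(\mathbf j^1).
$$

In $(E,B)$, the unknown $b$ always occurs with a factor $\omega$ or $k$. This proves the stated structure.

We have $\mathbf j^1=\mathcal RE^1$, where $E^1$ is $e^{i\zeta z}e_3$ plus the electric field of $(\mathbf j^1,0)$. At the origin, $E^1=\xi'e_3$ and $\mathbf j^1=(D\xi,0)$, where

$$
\xi''=D\xi,\qquad\xi(0)=0,\qquad\xi'(\infty)=1.
$$

In particular $\xi>0$ for $z>0$. With $a_0=\int_0^\infty yD\xi\,dy>0$, we obtain

$$
\Lambda=i(\zeta-ia_0\omega^2)+O(\lambda^3).
$$

This proves (5.7) unless $|\zeta-ia_0\omega^2|\lesssim\lambda^3$. In that remaining case, $|\omega|\approx\lambda$ and $\zeta$ is imaginary. Apply (3.4) and (5.2) to the pair $(i\omega\mathbf j^1,1)$ to get

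$$
\operatorname{Im}\Lambda=\omega\,\mathcal Q[E^1].
$$

It remains to show that $\mathcal Q[E^1]\gtrsim\lambda^2$. Fix a compact set of orbits with positive measure, symmetric under $p\mapsto-p$, on which $\nu>0$ and $h>0$. Form the integrals (5.4) for $E^1$.

The orbits $(p,h)$ and $(-p,h)$ have the same vertical motion and opposite horizontal velocities. Moreover, $E^1=\xi'e_3+O(\lambda)$ and $\int\hat V_3E_3^1\,ds=0$. Expanding the exponential gives

$$
I(p,h)+I(-p,h)=-2i\omega\int s\,\hat V_3\,\xi'(X_3)\,ds+O(\lambda^2)=2i\omega\int\xi(X_3)\,ds+O(\lambda^2).
$$

The last integral is bounded below. Since $|I|$ is the value of $|\mathcal W|$ at the end of the orbit, $\mathcal Q[E^1]\gtrsim\lambda^2$. ∎

### 5.5. Proof of Proposition 5.1

*Step 1: representation.* Extend the components $\rho$ and $J_\parallel$ of $\mathbf s$ beyond $T$ by higher-order reflection, and cut them off at $T+1$. Define $J_3=\int_z^\infty(\partial_t\rho+\nabla_{x_\parallel}\cdot J_\parallel)\,dz'$. The extension is conserved and costs one tangential derivative. The linear solution extends to all times by Volterra iteration, and each horizontal Fourier mode is bounded in time by (5.1).

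For $\operatorname{Im}\omega>0$, Maxwell's equations with a given current have at most one $L^2$ solution, since the vacuum operator is skew-adjoint. By Lemma 3.1, the Fourier–Laplace transform of $u$ is therefore the field of a pair satisfying $\mathcal T(\mathbf j,b)=(\hat{\mathbf s},0)$.

For $k\ne0$, Lemma 5.2 allows us to let $\operatorname{Im}\omega\downarrow0$ locally uniformly. For $k=0$ we have $\zeta=\omega$, so $M_1/\Lambda$ is regular at $\omega=0$, and the same passage is valid. Hence $\hat u=M\hat{\mathbf s}$ on the real axis.

We will use an elementary fact. Let $\mathfrak m(\omega)$ be continuous and supported in an interval of bounded length. Let $d$ be the minimum of $1$ and the distance to a set of at most four points. If $\mathfrak m$ is twice differentiable away from these points, then

$$
|\mathfrak m^{(j)}|\le Nd^{1/2-j}\ \ (j=1,2)\quad\Longrightarrow\quad\Big|\int e^{-i\omega t}\mathfrak m\,d\omega\Big|\lesssim N\langle t\rangle^{-3/2}.\tag{5.8}
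$$

To prove this, integrate by parts once. Estimate directly on $\{d\le1/|t|\}$, and integrate by parts again on the complement.

*Step 2: the regular part.* Let $\chi_0(\omega,k)$ be smooth, equal to $1$ for $\lambda\le\lambda_0$, and supported in $\{\lambda<2\lambda_0\}$. Put

$$
M_{\rm reg}=(1-\chi_0)M+\chi_0M_0.
$$

On the torus, take $\lambda_0$ so small that $\chi_0$ meets only the mode $k=0$, and include $\chi_0M_1/\Lambda$ in $M_{\rm reg}$.

Primes now denote total $\omega$-derivatives. We have

$$
\zeta'=\omega/\zeta,\qquad\zeta''=-|k|^2/\zeta^3,\qquad|\zeta|^2=\lambda\,\big||\omega|-|k|\big|.
$$

Lemma 5.3 and the formula for the derivative of an inverse give $\|M_{\rm reg}\|\lesssim\langle\lambda\rangle$ and

$$
\|M_{\rm reg}^{(j)}\|\lesssim\langle\lambda\rangle^4d^{1/2-j},\qquad j=1,2,\qquad d=\min\big\{1,\big||\omega|-|k|\big|\big\}.
$$

Apply (5.8) with a partition of unity in $\omega$. The time kernel of $(1+\omega^2+|k|^2)^{-3}M_{\rm reg}$ is then $O(\langle t\rangle^{-3/2})$, uniformly in $k$. Plancherel's theorem yields

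$$
\sup_z\langle z\rangle^{-2}\|u_{\rm reg}(t,\cdot,z)\|_{L^2_{x_\parallel}}\lesssim\int\langle t-t'\rangle^{-3/2}\|e^{2az}\partial^{\le6}\mathbf s(t')\|_{L^2}dt'.
$$

Apply this to twelve tangential derivatives and use Sobolev's inequality in $x_\parallel$. Together with the extension, this uses nineteen derivatives of $\mathbf s$. It proves all the assertions for $u_{\rm reg}$, and so completes the proof on the torus.

*Step 3: the surface wave in $\mathbb R^3_+$.* Let $\mathfrak m=\chi_0M_1/\Lambda$. Lemma 5.4 gives

$$
|M_1|\lesssim\lambda^2,\quad|M_1'|\lesssim\frac{\lambda^2}{|\zeta|},\quad|M_1''|\lesssim\frac{\lambda^3}{|\zeta|^3},\quad|\Lambda'|\lesssim\frac\lambda{|\zeta|},\quad|\Lambda''|\lesssim\frac{\lambda^2}{|\zeta|^3}.
$$

Using (5.7) and $|\zeta|+\Lambda_*\lesssim\lambda$, we obtain

$$
|\mathfrak m|\lesssim\frac{\lambda^2}{\Lambda_*},\qquad|\mathfrak m'|\lesssim\frac{\lambda^3}{|\zeta|\Lambda_*^2},\qquad|\mathfrak m''|\lesssim\frac{\lambda^4}{|\zeta|^3\Lambda_*^2}+\frac{\lambda^4}{|\zeta|^2\Lambda_*^3}.
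$$

Let $\Pi$ be the set of $\omega$ for which $\zeta\in ia_0|k|^2[\frac12,2]$.

Outside $\Pi$ we have $\Lambda_*\gtrsim|\zeta|+\lambda^2$. Thus $|\mathfrak m|\lesssim1$ and

$$
|\mathfrak m^{(j)}|\lesssim\lambda^{-3/2}\big||\omega|-|k|\big|^{1/2-j},\qquad j=1,2.
$$

The set $\Pi$ has measure $O(|k|^3)$. On it, put $\omega_*=(|k|^2-a_0^2|k|^4)^{1/2}$ and $d_*=\big||\omega|-\omega_*\big|+|k|^4$. Then $\Lambda_*\approx d_*/|k|\lesssim|k|^2$, and hence

$$
|\mathfrak m^{(j)}|\lesssim|k|^3d_*^{-1-j}\le|k|^{-3}d_*^{1/2-j},\qquad j=0,1,2.
$$

It follows that $\|\mathfrak m\|_{L^1_\omega}\lesssim1$ and $\|\mathfrak m'\|_{L^1_\omega}\lesssim|k|^{-1}$. Also, (5.8) applies with $N\approx|k|^{-3}$ and the points $\pm|k|,\pm\omega_*$. The time kernel of $\mathfrak m$ is therefore bounded by

$$
C\,\mathbf 1_{|k|\le2\lambda_0}\min\big\{1,\ |k|^{-1}|t|^{-1},\ |k|^{-3}|t|^{-3/2}\big\}.\tag{5.9}
$$

Splitting at $|k|=|t|^{-1/4}$ shows that the $L^1_k$ norm of (5.9) is $O(\langle t\rangle^{-5/4})$. The first two bounds show that its $L^2_k$ norm is $O(\langle t\rangle^{-3/4})$.

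Now convolve in time, using $\sup_k\|\hat{\mathbf s}(t,k)\|_Y\lesssim\|e^{2az}\mathbf s(t)\|_{L^1}$. Tangential derivatives only multiply $\chi_0$ by a polynomial. This gives the first assertion. For $|k|\ge\eta$, the kernel is $O_\eta(\langle t\rangle^{-3/2})$, which gives the second. ∎

## 6. Regularity Estimates for the Distributions

### 6.1. Extension of the Data to Negative Times

We first replace the initial data by sources supported in $-1\le t\le0$. The vector field

$$
A^*=\Big(-\int_z^\infty\mathcal B^{\rm in}_2\,dz',\ \int_z^\infty\mathcal B^{\rm in}_1\,dz',\ 0\Big)
$$

has curl $\mathcal B^{\rm in}$. Its trace on the wall is curl-free, so it equals $\nabla_{x_\parallel}\psi+p_\flat$ for a constant horizontal vector $p_\flat=O(\varepsilon)$. On $\mathbb R^2$ we have $p_\flat=0$ and may take $|\psi|\lesssim\varepsilon\langle x_\parallel\rangle^{-3}$.

Let $\Xi$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put

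$$
A^{\rm in}=A^*-\nabla\big((1-\Xi(z))\psi\big)-(1-\Xi(z))p_\flat,\qquad A^\flat=-\Xi(z-t)p_\flat .
$$

Then $A^{\rm in}_\parallel=0$ on the wall and $\mathcal B^{\rm in}=\nabla\times(A^{\rm in}+A^\flat|_{t=0})$. The field $u^\flat=(\mathcal E^\flat,\mathcal B^\flat)=(-\partial_tA^\flat,\nabla\times A^\flat)$ is an outgoing vacuum plane wave. It carries the horizontal magnetic flux on the torus.

Let $\chi(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge-\frac12$. For $t\le0$, prescribe

$$
\begin{gathered}
f=\chi\sum_{j\le21}\frac{t^j}{j!}f_j,\qquad u=(-\partial_t\tilde A,\nabla\times\tilde A)+\chi u^\flat,\\
\tilde A=\chi\Big(A^{\rm in}-\sum_{j\le21}\frac{t^{j+1}}{(j+1)!}\big(\mathcal E_j-\partial_t^j\mathcal E^\flat|_{t=0}\big)\Big).
\end{gathered}\tag{6.1}
$$

These functions satisfy the boundary conditions. They solve the evolution equations up to residuals that vanish at $t=0$ together with twenty derivatives. Extend the residuals by zero to $t>0$. The Maxwell residuals have twenty derivatives of size $O(\varepsilon)$ in $L^\infty_tL^2$. The Vlasov residual $r$ satisfies

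$$
|Z^{\le20}r|\lessapprox\varepsilon\varpi^{3/4}e^{-\beta H}\mathbf 1_{[-1,0]}(t).
$$

From now on $r$ is fixed and $\varepsilon\ll\varepsilon_1$. For any admissible $u$, define

$$
W=L^{-1}(\pm\hat v\cdot\mathcal E),\qquad R=L^{-1}r,\qquad f[u]=\mu(H-W)-\mu(H)+R.\tag{6.2}
$$

Let $\mathbf j[u]=(\rho[u],J[u])=\sum_\pm\pm\int(1,\hat v)f[u]\,dv$.

The quantity $H-W$ is the energy at emission, and $L(H-W)=0$. Thus $F[u]=\mu(H)+f[u]$ solves $LF=r$ with the correct inflow. If $u$ agrees with (6.1) for $t\le0$, then so does $f[u]$. In that case $F[u]$ solves the Vlasov equation for $t\ge0$ with the given data.

### 6.2. Estimates for the Nonlinear Response

Set

$$
\mathcal N=\|u\|_X+\|U_{10}\|_{\infty,\sigma}+\|U_{10}\|_{2,3/4}.
$$

**Proposition 6.1.** *Let $u$ and $u'$ be admissible.*

*(a) For $(p,\theta)=(2,0)$ and $j\le20$, and for $(p,\theta)\in\{(\infty,\sigma),(2,\frac34)\}$ and $j\le10$,*

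$$
\|\Gamma^{\le j}\mathbf j[u]\|^*_{p,\theta}\lesssim\varepsilon+\|U_j\|_{p,\theta}.
$$

*For $\theta\in\{0,\sigma\}$, we have $e^{\beta H/4}(|f[u]|+|\nabla_vf[u]|)\lesssim\langle t\rangle^{-\theta}(\varepsilon+\|U_1\|_{\infty,\theta})$.*

*(b) We have $\|\mathbf j[u]-\mathbf j[u']\|_{L^\infty_tL^2}\lesssim\|u-u'\|_{L^\infty_tL^2}$.*

*(c) The remainder $\mathbf n=\mathbf j[u]-\mathcal R\mathcal E$ satisfies*

$$
\|\partial^{\le19}\mathbf n\|^*_{2,\sigma}+\|\partial^{\le1}\mathbf n\|^*_{1,3/2}\lesssim\varepsilon+\mathcal N^2.
$$

*(d) For every tangential derivative $\partial^n$ of order $n\le20$, and every $t\le T$,*

$$
\int_{-1}^t\int_\Omega\partial^n\mathcal E\cdot\partial^nJ[u]\,dx\,dt'\ge-C\mathcal N(\varepsilon+\mathcal N^2).
$$

Part (c) loses a derivative because it compares two different flows. Part (d) replaces it at top order.

*Proof.* Assume first that $\Gamma^{\le20}u$ is continuous up to the wall. Put $\tilde U_j=U_j+\operatorname{av}U_j$. By Lemma 3.2,

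$$
\tilde U_{10}\lessapprox\min\{1,\mathcal N\langle t\rangle^{-\sigma}\}.
$$

Along a trajectory, $t$ and $x_\parallel$ vary by $O(H)$. Lemma 3.3 therefore gives

$$
\begin{aligned}
|Z^{\le j}W|+|\nabla_vZ^{\le j-1}W|&\lessapprox\tilde U_j,\\
|Z^{\le j}R|+|\nabla_vZ^{\le j-1}R|&\lessapprox\varepsilon e^{-\beta H/2}\langle t\rangle^{-2}\big(\varpi^{3/4}+\mathbf 1_{j>10}\tilde U_j\big).
\end{aligned}\tag{6.3}
$$

The gradient terms are omitted when $j=0$. Since $\varpi^{3/4}\in L^1\cap L^\infty$, Lemma 3.4 shows that $R$ contributes $O(\varepsilon)$ to every norm used below.

(a) We have $H-W\ge H/2$. In a product of derivatives of total order at most twenty, at most one factor has order above ten. The chain rule and (6.3) thus give

$$
\big|Z^{\le j}\big(\mu(H-W)-\mu(H)\big)\big|\lessapprox e^{-\beta H/2}\tilde U_j .
$$

The same bound, with $j=1$, holds for the $v$-gradient. Conormal derivatives of moments reduce to $Z$-derivatives by the identity

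$$
2z\partial_z\int\psi(v)f\,dv=\int\big(\psi\,Sf+\partial_{v_3}(v_3\psi)\,f\big)\,dv .
$$

Lemma 3.4 now proves (a).

(b) The difference $F[u]-F[u']$ equals $L^{-1}\big((\mathcal F'-\mathcal F)\cdot\nabla_vF[u']\big)$. By (a), $|\nabla_vF[u']|\lesssim e^{-\beta H/4}$. Apply Lemma 3.4.

(c) Let $W^0=L_0^{-1}(\pm\hat v\cdot\mathcal E)$. Then $L_0(W-W^0)=-\mathcal F\cdot\nabla_vW$, and so

$$
f[u]-\nu(H)W^0=R+\big[\mu(H-W)-\mu(H)-\nu(H)W\big]-L_0^{-1}\big(\nu(H)\,\mathcal F\cdot\nabla_vW\big).
$$

Apply at most nineteen tangential derivatives to the bracket and to the argument of $L_0^{-1}$. By (6.3), the results are $\lessapprox e^{-\beta H/2}\tilde U_{10}\tilde U_{20}$. With at most one derivative, they are $\lessapprox e^{-\beta H/2}\tilde U_{10}^2$.

For the first norm in (c), place the two factors in $L^\infty$ and $L^2$. For the second, place both in $L^2$. Lemma 3.4 proves (c).

(d) Let $W_n=L^{-1}(\pm\hat v\cdot\partial^n\mathcal E)$, using the perturbed flow. By (6.3),

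$$
|L(\partial^nW-W_n)|=\big|[\partial^n,\mathcal F\cdot\nabla_v]W\big|\lessapprox\tilde U_{10}\tilde U_{20}.
$$

No derivative is lost here, because at least one derivative falls on $\mathcal F$. Integrating along the trajectory and using the chain rule, we find

$$
\big|\partial^nf[u]-\nu(H-W)W_n-\partial^nR\big|\lessapprox e^{-\beta H/2}\mathcal N\langle t\rangle^{-\sigma}\tilde U_{20}.
$$

So $\partial^nJ[u]$ is the current of $\nu(H-W)W_n$, up to an error of $L^2$ norm $\lesssim(\varepsilon+\mathcal N^2)\langle t\rangle^{-\sigma}$. This error is integrable in time. Since $L(H-W)=0$, the main term satisfies

$$
\pm\hat v\cdot\partial^n\mathcal E\;\nu(H-W)W_n=\tfrac12L\big(\nu(H-W)W_n^2\big).
$$

Its integral over $\{t'\le t\}$ is nonnegative, because $\nu\ge0$ and $W_n$ vanishes on $\gamma_-$. This proves (d).

It remains to remove the extra regularity. Part (b) and the pointwise bound in (a) use only first derivatives, so they hold for all admissible fields. For the other statements, mollify $u$ in $(t,x_\parallel,\log z)$, using only earlier times. All norms increase by at most a fixed factor, which is harmless after decreasing $\varepsilon_1$.

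The mollified fields converge in $L^\infty_tL^2$, and their tangential derivatives up to order twenty converge in $L^2_{t,x}$. By (b), the currents converge. By (a), their derivatives converge weakly. The estimates therefore pass to the limit. ∎

## 7. Regularity Estimates for the Electromagnetic Fields

An *admissible solution* is an admissible field that agrees with (6.1) for $t\le0$ and solves Maxwell's equations with source $\mathbf j[u]$ and the conductor condition for $0\le t\le T$. Define the tangential part of $\mathcal N$ by

$$
\mathcal N_{\tan}=\sup_{t\le T}\|\partial^{\le20}u(t)\|_{L^2}+\|\partial^{\le10}u\|_{\infty,\sigma}+\|\partial^{\le10}u\|_{2,3/4}.
$$

### 7.1. Normal Derivatives

As in [10, Section 7], Maxwell's equations with a source $\mathbf j$ express $\partial_zu$ as a constant linear combination of $\partial u$ and $\mathbf j$. The curl equations give the tangential components, and the Gauss laws give the normal ones. Induction on the number of normal derivatives yields, for $t>0$,

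$$
U_j+|\Gamma^{\le j-1}\partial_zu|\lesssim|\partial^{\le j}u|+|\Gamma^{\le j-1}\mathbf j|.\tag{7.1}
$$

The source enters with one derivative fewer. For an admissible solution, Proposition 6.1(a) and induction on $j$ therefore give

$$
\mathcal N\lesssim\varepsilon+\mathcal N_{\tan}.\tag{7.2}
$$

### 7.2. Tangential and Temporal Derivatives

**Proposition 7.1.** *If $\varepsilon$ is small enough, every admissible solution satisfies $\mathcal N\le C_0\varepsilon$, with $C_0$ independent of $T$.*

*Proof.* The derivatives $\partial^n$ commute with Maxwell's equations and the boundary condition. The energy identity and Proposition 6.1(d) give

$$
\|\partial^{\le20}u(t)\|_{L^2}^2\lesssim\varepsilon^2+\mathcal N(\varepsilon+\mathcal N^2).\tag{7.3}
$$

Next, $\tilde u=u-\chi u^\flat$ satisfies Faraday's law, $\nabla\cdot\tilde{\mathcal B}=0$ and the conductor condition for all $t\le T$. It therefore solves the linear problem of Section 5 with

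$$
\mathbf s:=\big(\nabla\cdot\tilde{\mathcal E},\ \nabla\times\tilde{\mathcal B}-\partial_t\tilde{\mathcal E}\big)-\mathcal R\tilde{\mathcal E}.
$$

For $t\le0$, this source is $O(\varepsilon)$ in the norms of Proposition 5.1, by (6.1). For $t\ge0$ it equals $\mathbf n+\mathcal R(\chi\mathcal E^\flat)$. A particle present at time $t$ that has met the plane wave has $H\gtrsim t$. So the second term and its tangential derivatives are $O(\varepsilon e^{-ct})$ in the weighted spatial norms. By Proposition 6.1(c),

$$
\|\partial^{\le19}\mathbf s\|^*_{2,\sigma}+\|\partial^{\le1}\mathbf s\|^*_{1,3/2}\lesssim\varepsilon+\mathcal N^2.\tag{7.4}
$$

The local norms of $\chi u^\flat$ are $O(\varepsilon)$, since $z\approx\langle t\rangle$ on its support. Proposition 5.1 thus bounds the last two terms of $\mathcal N_{\tan}$ by $C(\varepsilon+\mathcal N^2)$. Together with (7.2), (7.3) and Young's inequality, this gives

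$$
\mathcal N_{\tan}\lesssim\varepsilon+\mathcal N_{\tan}^2 .
$$

The quantity $\mathcal N_{\tan}$ is continuous in $T$. For its top-order part this follows from Duhamel's formula, and the other parts involve only lower derivatives. At $T=0$ it is $O(\varepsilon)$. A continuity argument and (7.2) finish the proof. ∎

## 8. Global Existence

In this section we prove Theorem 2.2.

### 8.1. Global Existence and Regularity

Formula (6.1) gives an admissible solution with $T=0$. Suppose $u$ is an admissible solution up to some $T\ge0$. We extend it by a fixed time $\tau>0$.

Let $\mathcal A$ be the set of admissible fields on $(-\infty,T+\tau]$ that agree with $u$ for $t\le T$. Since $\|u\|_X\le C_0\varepsilon\ll\varepsilon_1$, higher-order reflection shows that $\mathcal A$ is nonempty. It is complete in the $L^\infty_tL^2$ metric, by weak-$*$ compactness.

For $u'\in\mathcal A$, let $\mathcal Su'$ solve the Maxwell evolution equations with current $J[u']$ and the residuals of Section 6.1, starting from zero at $t=-1$. By causality, it agrees with $u$ for $t\le T$. The Gauss laws hold for $t\ge0$, because $\mathbf j[u']$ is conserved there.

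For $T\le t\le T+\tau$, Proposition 6.1(a) and integration in time give

$$
\|\partial^{\le20}\mathcal Su'(t)\|_{L^2}+\|\Gamma^{\le19}\mathbf j[u'](t)\|_{L^2}\lesssim C_0\varepsilon+\tau\varepsilon_1.
$$

By (7.1), $\|\mathcal Su'\|_X$ obeys the same bound. By Proposition 6.1(b), $\mathcal S$ has Lipschitz constant $O(\tau)$. For small $\tau$, independent of $T$, it is therefore a contraction of $\mathcal A$.

The fixed point is an admissible solution, so Proposition 7.1 applies again. Iterating gives a global solution with $\mathcal N\le C_0\varepsilon$.

The decay (2.5) follows from Proposition 6.1(a). The formula for $\partial_zu$ in Section 7.1 shows that $u$ is $C^1$ and satisfies the uniform Lipschitz bound. The regularity of $F_\pm$ follows from Lemma 3.3, whose factor $\alpha$ gives continuity at $\gamma_0$.

### 8.2. Uniqueness and Non-Negativity

Let $(F',u')$ be another solution in the stated class. Then $F'-F$ is the integral of $(\mathcal F-\mathcal F')\cdot\nabla_vF$ along the characteristics of $u'$. On a bounded time interval, $H$ changes by a bounded amount along these characteristics. Since $|\nabla_vF|\lesssim e^{-\beta H/4}$, preservation of measure gives

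$$
\|(J'-J)(t)\|_{L^2}\le C_T\int_0^t\|u'-u\|_{L^2}dt'.
$$

The Maxwell energy inequality and Gronwall's inequality give $u'=u$, and then $F'=F$. Nonnegativity is transported along characteristics.

### 8.3. Scattering

Let $\mathcal U(t)$ be the unitary vacuum Maxwell group. By (7.4), $\mathbf s\in L^1_tL^2$. On the torus, Proposition 5.1 also gives $\mathcal R\tilde{\mathcal E}\in L^1_tL^2$. Hence $\mathcal U(-t)u(t)$ converges in $L^2$.

In $\mathbb R^3_+$, the same argument applies to the frequencies $|k|\ge\eta$. By (5.1) and dominated convergence, the $L^\infty_tL^2$ norm of the remaining part tends to zero with $\eta$. So $\mathcal U(-t)u(t)$ converges in this case too. The limit is divergence-free because $\|\rho[u](t)\|_{L^2}\to0$.

In $\mathbb R^3_+$, reflect $u_\infty$ across the wall and approximate it in $L^2$ by source-free waves with Schwartz data. These waves tend to zero uniformly. Since $u(t)$ is uniformly Lipschitz, it follows that $\|u(t)\|_{L^\infty}\to0$. This completes the proof of Theorem 2.2. ∎

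## 9. Instability of Dilute Beams in $\mathbb T^2\times\mathbb R_+$

A beam with a suitable transit time gives energy to an oscillating field. This effect is classical in microwave electronics [2]. Here it turns the vacuum threshold resonance into an unstable eigenvalue.

*Proof of Theorem 2.3.* Take $0\le G\in C_c^\infty(\{v_3>0\})$ and set $G_\pm(v)=m_\pm^{-3}G(v/m_\pm)$. Let $F_0(z,v)$ be the steady free-fall distribution with unit mass and inflow $G$. It is smooth and compactly supported away from $\gamma_0$.

The distributions $\eta m_\pm^{-3}F_0(z,v/m_\pm)$ have no net charge or current, so they form a steady state with zero fields. After rescaling momenta, their linear response is $\eta'\mathcal R_0$, where $\eta'=\eta(m_+^{-1}+m_-^{-1})$ and

$$
\mathcal R_0(E,B)=-\int(1,\hat v)\int_0^{t_{\bf b}}e^{i\vartheta}\big((E+\hat V\times B)\cdot\nabla_vF_0\big)(X_3,V)\,d\tau\,dv .
$$

This current is conserved and is supported in a fixed bounded interval of heights.

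*Step 1: the dispersion relation.* Fix a lattice frequency $k\ne0$. For complex $\zeta$ near $0$, put $\omega=(|k|^2+\zeta^2)^{1/2}$ and take $b=1$ in (3.2). For small $\eta'$, a Neumann series solves $\mathbf j=\eta'\mathcal R_0(E,B)$, holomorphically in $(\zeta,\eta')$.

By (3.3), the condition $A_3'(0)=0$ takes the form $i\zeta+\eta'P(\zeta,\eta')=0$ with $P$ holomorphic. It has a solution

$$
\zeta=i\eta'P_0+O(\eta'^2),\qquad P_0=P(0,0).
$$

Suppose that $\operatorname{Re}P_0>0>\operatorname{Im}P_0$. Then $\zeta$ lies in the open first quadrant for small $\eta>0$. The fields decay exponentially in $z$, and

$$
\operatorname{Im}\omega=\frac{\operatorname{Im}\zeta^2}{2|k|}+O(\eta^4)\approx\eta^2.
$$

By Lemma 3.1, this is the required growing mode. It remains to choose $G$ and $k$ so that $P_0$ lies in the open fourth quadrant.

*Step 2: a formula for $P_0$.* At $\zeta=\eta'=0$ we have $\omega=|k|$, and the Lorentz force is

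$$
\mathcal F_0=i(\omega-k\cdot\hat v_\parallel)e_3+i\hat v_3k.
$$

Follow the orbits forward until the exit time $t_{\bf f}$, and define

$$
\Psi(z,v)=\int_0^{t_{\bf f}}\exp\Big(i\int_0^\tau(\omega-k\cdot\hat V_\parallel)\,d\tau'\Big)\hat V_3(\tau)\,d\tau .
$$

Preservation of measure and an integration by parts in $v$ give

$$
P_0=\iint F_0\,\mathcal F_0\cdot\nabla_v\Psi\,dz\,dv=\int_{v_3>0}G(v)\,\hat v_3\,\mathcal P(v)\,dv .
$$

Here $\mathcal P(v)$ is the time integral of $\mathcal F_0\cdot\nabla_v\Psi$ over the orbit launched with momentum $v$. It is continuous in $v$.

*Step 3: choice of two beams.* Fix $\theta>0$ and take the launch momentum $v_\theta=(g\theta/|k|)e_3$. The flight time is $t_*=2\theta/|k|$. On this vertical orbit,

$$
\Psi=-z-i\omega\int_0^{t_{\bf f}}e^{i\omega\tau}X_3(\tau)\,d\tau.
$$

As $|k|\to\infty$, we have $\partial_{v_3}X_3(\tau)=\tau(1+O(|k|^{-2}))$, $\nabla_{v_\parallel}\Psi=O(|k|^{-2})$ and $\hat v_3k=O(1)$. Therefore

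$$
\mathcal P(v_\theta)=\omega^2\int_0^{t_*}\tau(t_*-\tau)e^{i\omega\tau}d\tau+O(|k|^{-3})=\frac4{|k|}e^{i\theta}(\sin\theta-\theta\cos\theta)+O(|k|^{-3}).
$$

For $\theta=\pi/6$ and $\theta=4\pi/3$, the leading terms have arguments $\pi/6$ and $-2\pi/3$. The positive cone spanned by these two directions contains the fourth quadrant.

Fix a large lattice frequency $k$. Let $G$ be a sum of two narrow bumps centered at $v_{\pi/6}$ and $v_{4\pi/3}$. For suitable positive weights, $\operatorname{Re}P_0>0>\operatorname{Im}P_0$. ∎
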